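\documentclass[11pt, letterpaper]{amsart}

\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}
\allowdisplaybreaks

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\sS}{\mathscr S}
\newcommand{\bH}{\mathbf H}
\newcommand{\bV}{\mathbf V}
\newcommand{\bc}{\mathbf c}
\newcommand{\bd}{\mathbf d}
\newcommand{\be}{\mathbf e}
\newcommand{\bg}{\mathbf g}
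\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fr}{\mathfrak r}
\newcommand{\sfD}{\mathsf D}
\newcommand{\sfS}{\mathsf S}
\newcommand{\sff}{\mathsf f}
\newcommand{\sfm}{\mathsf m}
\newcommand{\sfn}{\mathsf n}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\avg}{avg}

\title{Mean curvature flow with generic initial data in $\RR^6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Huisken's genericity conjecture holds in $\RR^6$: almost every leaf of a foliation by closed embedded hypersurfaces flows through multiplicity-one spherical and cylindrical singularities only. Nothing is assumed about entropy or multiplicity.
\end{abstract}

\maketitle

\section{Introduction}

A closed embedded hypersurface $M^n\subset\RR^{n+1}$ that moves by its mean curvature vector develops singularities in finite time. These are modeled on self-shrinkers, of which there are far too many to classify. Huisken conjectured that only round spheres and cylinders occur when $M$ is generic \cite[\#8]{IlmP}. We prove this in $\RR^6$ (see Theorem \ref{thm:main} for the precise statement).

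\begin{theorem}[Generic flow in $\RR^6$, informal]\label{thm:informal}
Every closed embedded hypersurface $M^5\subset\RR^6$ is a $C^\infty$ limit of hypersurfaces whose mean curvature flows have, up to extinction, only multiplicity-one singularities modeled on $\SS^k\times\RR^{5-k}$, $1\le k\le5$.
\end{theorem}

In $\RR^3$ the conjecture follows from work of Chodosh--Choi--Mantoulidis--Schulze \cite{CCMS1,CCS,CCMS3} and Bamler--Kleiner \cite{BK}, building on Colding--Minicozzi \cite{CM1}. The closest result in higher dimensions is due to Chodosh--Mantoulidis--Schulze \cite{CMS}. They treat $\RR^4$ and $\RR^5$ when the entropy is at most $2$ or a strong multiplicity-one conjecture holds, and $\RR^6$ when the entropy is at most $\lambda(\SS^1)$. They point out that in $\RR^6$ their method is inconclusive even if the multiplicity-one conjecture is granted \cite[Appendix A]{CMS}.

\subsection{The obstruction in $\RR^6$}
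Consider a foliation $\{M_s\}$ of initial data and a non-generic shrinker $\Sigma$, with first stability eigenvalue $\mu(\Sigma)<-1$. The leaves that resemble $\Sigma$ in a given parabolic ball of radius $r$ form a set of measure about $r^{-2\mu(\Sigma)}$. If $\Sigma$ splits off $\RR^D$, one expects $r^{-D}$ such balls. The method of \cite{CMS} therefore needs $-2\mu(\Sigma)>D$. This is automatic if $D\le2$. For the shrinkers $\Sigma^2\times\RR^3\subset\RR^6$ it asks that $\mu(\Sigma^2)<-\frac32$, which is not known.

We do not prove this inequality. Instead we show that the leaves with a non-generic singularity can be sorted into about $r^{-2}$ classes, even if their singular points need $r^{-3}$ balls. To do so we follow the flow along a piece of the spine whose radius $\rho$ may be far larger than $r$, and control many derivatives of its cross-section in the spine directions. As long as the cross-section stays nearly constant, the piece counts as one class. When it does not, the singular points lie near the zero set of a polynomial, and one dimension is saved. This is the mechanism behind Yomdin's quantitative Sard theorem and his estimates for volume growth \cite{Y1,Y2}. It does not require uniqueness of tangent flows. It does require smooth dependence of the flow on parameters through the cylindrical singularities that may form along the ends of $\Sigma^2$.

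\subsection{Multiplicity}
The multiplicity-one conjecture is open for $n\geq3$, so we also need a substitute for it. We show that, for almost every leaf, the flow at a first non-generic singular point is close to a smooth multiplicity-one shrinker at most scales. As in Bamler--Kleiner \cite{BK}, we integrate the logarithm of a separation function against the backward heat kernel. Our separation function is a variant of the two-point functions of Andrews, Andrews--Langford--McCoy and Brendle \cite{And,ALM,Bre}. The genus bound used in \cite{BK} is replaced by the instability of necks: they make the Jacobi field of the foliation grow, and very fast growth occurs only on a null set of leaves.

\subsection{Definitions}
A \emph{shrinker} is a smooth properly embedded hypersurface $\Sigma$ with $\bH+\frac12x^\perp=0$. Its flow is $\cM_\Sigma(t)=\sqrt{-t}\,\Sigma$, $t<0$. It is \emph{generic} if it is a rotation of $\SS^k(\sqrt{2k})\times\RR^{n-k}$ with $k\geq1$, and \emph{non-generic} if it is neither generic nor flat. A point of a Brakke flow is \emph{regular} if the flow is smooth with multiplicity one nearby. A singular point is \emph{generic} if some tangent flow there is a generic shrinker with multiplicity one, and \emph{non-generic} otherwise. See \cite[Section 2]{CCMS1} for background on unit-regular integral Brakke flows and entropy.

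\subsection{Main theorem and applications}

\begin{theorem}\label{thm:main}
Let $2\le n\le5$, and let $\{M_s\}_{s\in[-1,1]}$ be a smooth foliation of a region in $\RR^{n+1}$ by boundaries of nested compact domains. For almost every $s$ there is a unit-regular integral Brakke flow starting at $M_s$ that has no non-generic singular point.
\end{theorem}

The main case is $n=5$. For $n\le4$, Sections \ref{sec:surfaces}--\ref{sec:charts} are not needed.

By \cite{BL,HW}, such a flow is unique, the level set flow does not fatten, and nearby flows also have only generic singularities (see also \cite[Sections 1 and 2]{DHS}). This gives the first assertion below. The second then follows from the theorem of Daniels-Holgate--Hershkovits--Sz\'ekelyhidi that generic singularities can be made nondegenerate, and hence isolated, by perturbing the initial data \cite[Theorem 1]{DHS}.

\begin{corollary}
The closed embedded hypersurfaces of $\RR^6$ whose flow is unique and has only generic singularities form an open and dense set in the $C^\infty$ topology. Those whose flow has finitely many singular points are dense in the $C^2$ topology.
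\end{corollary}

\begin{remark}
The conjecture remains open for $n\ge6$. In $\RR^7$ one would have to save two dimensions along $\Sigma^2\times\RR^4$, and to treat cross-sections $\Sigma^3$ whose ends are themselves non-generic.
\end{remark}

\subsection{Organization}
Section \ref{sec:prelim} collects the results we quote. Section \ref{sec:mult} deals with multiplicity. Section \ref{sec:surfaces} describes the cross-sections $\Sigma^2$, and Section \ref{sec:linear} contains the linear estimates near $\Sigma^2\times\RR^3$. The subdivision of the spine is carried out in Section \ref{sec:charts}. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}.

\section{Preliminaries and notation}\label{sec:prelim}

\subsection{Flows}
Fix $\Lambda\geq 2$. A \emph{flow} is a unit-regular integral Brakke flow of hypersurfaces, of dimension at most $6$ and entropy at most $\Lambda$. Shrinkers obey the same bounds. Constants may depend on $\Lambda$, and we pass to subsequences without comment. Flows subconverge to flows, and the convergence is smooth near regular points of the limit \cite{Ilm,Wh2}.

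For $X=(x,t)$ let $P_r(X)=B_r(x)\times(t-r^2,t+r^2)$, and let $\cM_{X,r}$ be the parabolic dilation of $\cM-X$ by $1/r$. We say that $\cM$ is \emph{$\eta$-close to $\Sigma$ at $(X,r)$} if, in $B_{1/\eta}\times[-2,-1]$, the flow $\cM_{X,r}$ is a multiplicity-one graph over $\cM_\Sigma$ with $C^2$ norm at most $\eta$.

Write $\Box=\partial_t-\Delta$ and $J=\Box-|A|^2$. Solutions of $Ju=0$ are \emph{Jacobi fields}. Put $\tau=-t$. Let $\Phi$ be the backward heat kernel centered at the origin, and let $\bV=\bH+x^\perp/2\tau$. On a smooth flow, Huisken's formula reads
\begin{equation}\label{eq:huisken}
\frac d{dt}\int\psi\,\Phi=\int(\Box\psi-|\bV|^2\psi)\,\Phi .
\end{equation}
The Gaussian density ratios are denoted by $\Theta(X,r)$. We call $X$ \emph{$\delta$-pinched on $[r,r']$} if $1\le\Theta(X,r)$ and $\Theta(X,r')\le\Theta(X,r)+\delta$.

\subsection{Stable hypersurfaces}
Complete stable properly embedded minimal hypersurfaces of dimension at most $6$ with Euclidean volume growth are flat \cite{SS}. We also use the following theorem of Wickramasekera \cite[Theorems 18.1 and 19.1]{Wic}.

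\begin{theorem}\label{thm:wic}
Consider stationary integral $m$-varifolds in a smooth Riemannian $(m+1)$-manifold.
\begin{enumerate}
\item[(a)] Suppose that the regular part is stable, and that the support is nowhere locally a union of three or more $C^{1,\alpha}$ hypersurfaces meeting along a common boundary. Then the singular set is empty if $m\le6$ and discrete if $m=7$.
\item[(b)] If the supports of two such varifolds, not necessarily stable, meet in an $\cH^{m-1}$-null set, then they are disjoint.
\end{enumerate}
\end{theorem}

\subsection{Shrinkers}
Let $L=\Delta-\frac12x\cdot\nabla+|A|^2+\frac12$, and let $\mu(\Sigma)$ be the bottom of the Dirichlet spectrum of $-L$ in Gaussian $L^2$. Recall that $L\nu=\frac12\nu$ and $LH=H$. The time $-1$ slices of self-similar flows are called $F$-stationary varifolds. We use three facts.
\begin{enumerate}
\item[(S1)] The supports of two nonzero $F$-stationary varifolds intersect \cite{CCMS1}.
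\item[(S2)] Every shrinker has $\mu\le-\frac12$, and every non-generic shrinker has $\mu<-1$ \cite{CM1}.
\item[(S3)] The set of hyperplanes and generic shrinkers has a weak neighborhood $\cU$ whose closure contains no other $F$-stationary integral varifold \cite{CIM}.
\end{enumerate}
If $X$ is $\delta$-pinched on $[r/2,2r']$ with $\delta$ small, then the slices $\cM_{X,\varrho}(-1)$, $\varrho\in[r,r']$, vary slowly and are close to $F$-stationary varifolds. By (S3), either all of them lie in $\cU$ or none of them lies in $\overline\cU$.

Let $\cK(\mu_0)$ be the set of shrinkers with $\mu\ge-\mu_0$.

\begin{lemma}\label{lem:K}
The elements of $\cK(\mu_0)$ satisfy $|A|\le C(\mu_0)(1+|x|)$, and $\cK(\mu_0)$ is compact under smooth multiplicity-one convergence. There is $\kappa_0\in(0,1)$ such that $\mu(\Sigma)\le-1-2\kappa_0$ for every non-generic shrinker.
\end{lemma}
\begin{proof}
If the curvature bound failed, a blow-up would give a non-flat stable minimal hypersurface, contrary to \cite{SS}. Convergence with multiplicity would give a positive solution of $Lv=0$, contrary to (S2). The last claim follows from (S2), (S3), the compactness of $\cK(2)$, and the upper semicontinuity of $\mu$.
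\end{proof}

\begin{lemma}[{cf.\ \cite[Proposition 2.2]{CCMS2}}]\label{lem:spine}
Let $\Sigma,\Sigma'$ be shrinkers, with $\Sigma$ non-generic. If $\cM_\Sigma$ and $\cM_{\Sigma'}+(x',t')$ do not cross, then $\Sigma'=\Sigma$, $t'=0$, and $\Sigma$ is invariant under translation along $x'$.
\end{lemma}
\begin{proof}
Blowing down, $\Sigma$ and $\Sigma'$ do not cross, so they agree by (S1) and the maximum principle. We may replace $(x',t')$ by $(hx',h^2t')$ for any $h>0$. Letting $h\to0$ shows that $\langle x',\nu\rangle$ has a sign, so it vanishes because $\mu<-\frac12$. Then $t'H$ has a sign, so it vanishes because $\mu<-1$. Finally, $H\not\equiv0$.
\end{proof}

Embedded shrinking curves are lines and circles. Hence a non-generic shrinker in $\RR^{n+1}$ is invariant in at most $n-2$ directions.

\subsection{Ball curvature and regularity scale}
At a regular point $(x,t)$ set
\[
Z_\pm(x,t)=\sup_{y\in\cM(t)\setminus\{x\}}\frac{2\langle\pm\nu(x),y-x\rangle_+}{|y-x|^2},\qquad W=Z_++Z_- .
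\]
The tangent balls at $x$ of radius $1/W$ miss $\cM(t)$, and $|A|\le CW$. The \emph{regularity scale} $r_\cM(P)$ is the supremum of those $r$ for which $\cM$ is regular in $P_r(P)$ and satisfies $W\le1/r$ there.

\subsection{Convex models}
A \emph{convex model} is an ancient flow whose blow-down is a generic shrinker with multiplicity one. The following is the classification and canonical neighborhood theorem of Bamler--Lai \cite{BL}, combined with the theory of noncollapsed flows \cite{HK} and with \cite{Wh2}.

\begin{theorem}\label{thm:BL}
\begin{enumerate}
\item[(a)] Convex models are convex, noncollapsed, and smooth until they become extinct. They sweep out all of space, have bounded curvature up to any regular time, and satisfy $C^{-1}\le Hr_\cM\le C$. A limit of convex models is a convex model, a hyperplane, or empty.
\item[(b)] Let $\cM_i$ converge, for $t<0$, to a flow that has at $X=(x,0)$ a tangent flow which is empty, or a hyperplane or generic shrinker with multiplicity one. If $X_i\to X$ and $r_i\to0$, then every limit of $(\cM_i)_{X_i,r_i}$ is a convex model, a multiplicity-one hyperplane, or empty.
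\end{enumerate}
\end{theorem}

In particular, the non-generic singular points of a flow form a closed set.

\section{Multiplicity one at most scales}\label{sec:mult}

Until Section \ref{subsec:random}, we consider smooth properly embedded flows of dimension $m\le6$, and their limits.

\subsection{Two differential inequalities}

\begin{lemma}\label{lem:twopoint}
There are constants $c_0>0$ and $C_0\geq1$, and a function $f$ with $W/8\le e^f\le W$, such that on $\{W>0\}$, in the sense of distributions,
\begin{align}
\Box\log W&\le|A|^2-|\nabla\log W|^2,\label{eq:W}\\
\Box f&\le C_0|A|^2\,\mathbf 1_{\{|A|\ge c_0W\}}.\label{eq:f}
\end{align}
\end{lemma}
\begin{proof}
Both functions will be locally suprema of compact families of smooth functions. They are thus semiconvex, and it suffices to prove the inequalities in the viscosity sense.

Fix $x$, a unit normal $N$, and a principal frame with $\nabla_iN=-\lambda_ie_i$. Let $z=y-x$, and suppose that $\Psi(N,z)$ is maximal at $y\ne x$. We have $\Box N=|A|^2N$, and the position vector is caloric. So for any orthonormal frame $e_i'$ at $y$,
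\begin{equation}\label{eq:coupling}
\Box\sup_y\Psi\le|A|^2D_N\Psi\cdot N-\sum_iD^2\Psi\big[(-\lambda_ie_i,\;e_i'-e_i)\big],
\end{equation}
where $D^2\Psi[\cdot]$ is the Hessian quadratic form.

Take $\Psi=Z=2\langle N,z\rangle/|z|^2$, and let $e_i'$ be the reflection of $e_i$ across $z^\perp$. With $p_i=2\langle z,e_i\rangle/|z|^2$, this gives Brendle's formulas \cite{Bre}
\begin{equation}\label{eq:brendle}
\nabla_iZ=(Z-\lambda_i)p_i,\qquad\Box Z\le|A|^2Z-2\sum_i(Z-\lambda_i)p_i^2 .
\end{equation}
They also hold, with other $p_i$, when the supremum is not attained. If $Z=0$, use the lower barrier $0$ and $p_i=0$. Otherwise $Z=\lambda_1$ is the largest principal curvature. Since the osculating ball is not crossed, the cubic form $\nabla A$ vanishes on the top eigenspace. Put $p_j=\nabla_jA_{11}/(\lambda_1-\lambda_j)$ if $\lambda_j<\lambda_1$, and $p_j=0$ otherwise. Extend $e_1$ to a unit field $V$ whose only nonzero first derivative at $x$ is $\nabla_1V=\sum p_je_j$. By the Codazzi equations and $\Box A=|A|^2A$, the lower barrier $A(V,V)$ satisfies \eqref{eq:brendle}.

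Now add \eqref{eq:brendle} for the two sides. Since $(Z_+-\lambda_i)+(Z_-+\lambda_i)=W$, Cauchy--Schwarz gives $\Box W\le|A|^2W-2|\nabla W|^2/W$. This is \eqref{eq:W}.

For \eqref{eq:f}, let $\vartheta$ be the angle between $z$ and the normal line at $x$, and fix a small $\vartheta_0$. Choose a smooth function $G(\vartheta)$ that is constant on $[0,\vartheta_0]$, equals $-\log\cos\vartheta$ on $[2\vartheta_0,\frac\pi2)$, and satisfies $0\le G'\le C\vartheta_0$ and $|G''|\le C$ in between. Set
\[
f=\sup_y\Psi,\qquad\Psi=-\log|z|-G(\vartheta).
\]
Then $W/8\le e^f\le W$, and $Z:=2e^f\ge|\lambda_i|$ for all $i$. There are three cases.

Suppose the supremum is attained with $\vartheta\ge2\vartheta_0$, or as $y\to x$. Then \eqref{eq:brendle} gives $\Box f\le|A|^2-\sum(1-\lambda_i^2/Z^2)p_i^2\le|A|^2$. If $|A|<c_0W$, then $y\neq x$ and $\sum p_i^2\ge cZ^2$, so $\Box f\le0$.

In the other two cases, let $e_i'$ be obtained from $e_i$ by the smallest rotation that matches the tangent planes. Only one direction moves, and we call its displacement $v$. If $\vartheta\le\vartheta_0$, then \eqref{eq:coupling} gives $\Box f\le-|v|^2|z|^{-2}\cos\vartheta\le0$.

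If $\vartheta_0<\vartheta<2\vartheta_0$, the angle of rotation is $\vartheta+\arctan G'$. So $|v|\ge\vartheta_0/2$, and $v$ makes an angle $O(\vartheta_0)$ with $\pm z$. In polar coordinates, $|z|^2D_z^2\Psi[v]=|v|^2(1-O(\vartheta_0^2))\geq c$. The remaining terms in \eqref{eq:coupling} are $O(|A|^2+|A|/|z|)$, and $1/|z|$ is comparable to $W$. Hence $\Box f\le C|A|^2-cW^2$.
\end{proof}

\begin{lemma}\label{lem:flat}
There is $c_1>0$ with the following property. If $r=r_\cM(P)$ satisfies $rW(P)\le c_1$, then $\iint_{P_{r/c_1}(P)}H^2\ge c_1r^m$.
\end{lemma}
\begin{proof}
Otherwise there are flows with $r=1$, $W(P)\to0$, and $\iint H^2\to0$ on compact sets. Their limit is a time-independent stationary varifold. It lies in a hyperplane and has multiplicity one near $P$, so it is that hyperplane. The convergence is then smooth everywhere, and $r\to\infty$, which is absurd.
\end{proof}

\subsection{Limits carrying a positive Jacobi field}
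Given a Jacobi field $u>0$ and a constant $U>0$, put
\[
\varpi=\frac U{U+u},\qquad\tilde w=\log(2\varpi u),\qquad\fe=\varpi\big(|A|^2+|\nabla\log u|^2\big).
\]
Since $\Box\log u=|A|^2+|\nabla\log u|^2$, we have
\begin{equation}\label{eq:logu}
\fe\le\Box\tilde w\le2\fe,\qquad\Box\log(1+u/U)\ge(1-\varpi)|A|^2 .
\end{equation}
Also, for $k>0$ the function $\psi=u/(u+k)$ satisfies
\begin{equation}\label{eq:band}
\Box\psi=\psi(1-\psi)\big(|A|^2+2\psi|\nabla\log u|^2\big).
\end{equation}

Consider a convergent sequence $\cM_i$ along which either $\iint H^2$ or $\iint|\bV|^2$ tends to zero on compact sets. In the first case the limit is static, and we put $\sigma=t$. In the second case we pass to the rescaled flows $\tau^{-1/2}\cM_i(t)$ with time $\sigma=-\log\tau$, so that the limit is again independent of $\sigma$. Let $P$ be a regular point of the limit at $\sigma=0$. Let $\Sigma$ be the component of the regular set that contains $P$, and let $D\subset\Sigma$ be a small disc about $P$. We regard functions on $\cM_i$ as functions on compact subsets of $\Sigma\times\RR$.

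\begin{lemma}\label{lem:closed}
Let $u_i>0$ be Jacobi fields with $u_i(P)=1$, and let $U_i\to\infty$. Suppose that $\limsup_i\int_{-1}^\ell\int_D\fe_i\le C_1(\ell+1)$ for all $\ell\geq1$. Then $u_i$ subconverges to a positive Jacobi field on $\Sigma\times(0,\infty)$, and $\Sigma$ is properly embedded. The spectrum of the second variation form of $\Sigma$ has a lower bound that depends only on $C_1$ and the geometry of $D$.
\end{lemma}
\begin{proof}
\emph{Step 1: growth.} By the Harnack inequality, $u_i\le C$ on $D$ at $\sigma=-\frac12$. Test \eqref{eq:logu} with a fixed cutoff on $D$, and use $|\nabla\tilde w|^2\le\fe$. It follows that an average of $\tilde w_i$ at time $\ell$ is at most $C(\ell+1)$. As $U_i\to\infty$, the Harnack inequality now gives a positive limit $u$ with $\log u(P,\ell)\le C(\ell+1)$. Comparison with Dirichlet eigenfunctions of compact subdomains as $\ell\to\infty$ gives the spectral bound.

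\emph{Step 2: cutoffs.} We claim that there are Lipschitz functions $\phi_j\colon\Sigma\to[0,1]$ that vanish near $\overline\Sigma\setminus\Sigma$, tend to $1$ locally uniformly on $\Sigma$, and have Dirichlet integral tending to zero on bounded sets.

Let $\zeta$ be a cutoff in spacetime. Test \eqref{eq:band} with $\zeta^2$. Since $0\le\psi\le1$ and $\iint H^2$ is bounded, we obtain
\[
\iint_{\{|\log u_i-\ell|\le1\}}\big(|A|^2+|\nabla\log u_i|^2\big)\zeta^2\le C\qquad\text{for all }i\text{ and all }\ell\in\RR.
\]
Let $\chi$ be a bump function equal to $1$ near $0$, and let $\chi_i=\chi(\log u_i/\ell_1)$. Then $\iint|\nabla\chi_i|^2\zeta^2\le C/\ell_1$ and $\iint(|A|^2\chi_i^2+|\Box\chi_i^2|)\zeta^2\le C(\ell_1)$.

By \eqref{eq:W}, the function $\psi=(1+kW)^{-1}$ satisfies
\[
\Box\psi\ge-|A|^2+2\psi^2(1-\psi)|\nabla\log W|^2 .
\]
Testing with $\chi_i^2\zeta^2$ gives $\iint_{\{|\log W-\ell|\le1\}}|\nabla\log W|^2\chi_i^2\zeta^2\le C(\ell_1)$ for all $\ell$. So $\chi_i\,\chi((\log W)_+/\ell_2)$ has spacetime Dirichlet integral at most $C/\ell_1+C(\ell_1)/\ell_2$. Let $i\to\infty$, take $\ell_2\gg\ell_1\gg1$, and restrict to a suitable time slice.

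On the support of the resulting function, $W$ is bounded. On bounded sets $\lim_i\iint_{P_r}H^2=O(r^{m+2})$, so Lemma \ref{lem:flat} bounds the regularity scale from below on this support. The support therefore stays away from $\overline\Sigma\setminus\Sigma$, and the claim follows. Note for later use that if $\iint|A|^2$ is bounded, then Step 2 works with $\chi_i=1$ and needs no Jacobi field.

\emph{Step 3: regularity.} Using the $\phi_j$, we see that $\Sigma$ is by itself a stationary (or $F$-stationary) varifold, and that the spectral bound extends to the regular part of $\overline\Sigma$. By the trace inequality, the $\phi_j$ also exclude the junctions in Theorem \ref{thm:wic}(a). Multiply the area element of $\Sigma\times\RR$ by $e^{pz}$, where $z$ is the new coordinate. For large $p$, this makes $\overline\Sigma\times\RR$ stable in a conformal metric. Its singular set is discrete and translation invariant, hence empty.

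Thus $\overline\Sigma$ is smooth. The set $\overline\Sigma\setminus\Sigma$ has zero capacity, so it is $\cH^{m-1}$-null. The rest of the limit varifold is stationary and meets $\overline\Sigma$ only in this set. By Theorem \ref{thm:wic}(b) it does not meet $\overline\Sigma$ at all. Hence $\overline\Sigma=\Sigma$.
\end{proof}

The next lemma says that the curvature in \eqref{eq:f} is accompanied either by motion or by a much larger amount of $\fe$. Let $\cM[P,\varrho]$ be the component of $\cM\cap P_\varrho(P)$ that contains $P$.

\begin{lemma}\label{lem:three}
For every $\eps>0$ there is $R_1$ with the following property. Let $P=(x,t)$ satisfy $r_\cM(P)=1$, $|A|(P)\ge c_0W(P)$, and $u(P)\le U/R_1$. Then one of the following holds.
\begin{enumerate}
\item[(a)] $\iint_{P_{R_1}(P)}H^2\ge1/R_1$.
\item[(b)] For some $\ell\in[1,R_1]$, the tube $\cT=\cM\cap(B_{1/2}(x)\times(t-\ell,t+\ell))$ satisfies $\iint_\cT\fe\ge\ell/\eps$, and $C^{-1}\le r_\cM\le C$ on $\cT$. Here $C$ does not depend on $\eps$.
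\item[(c)] For some $\varrho\le R_1$, $\iint_{\cM[P,5\varrho]}|A|^2\le\eps\iint_{\cM[P,\varrho]}\fe$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take counterexamples with $R_1\to\infty$. As (a) fails, the limit is static, and $|A|(P)\ge c_0c_1$ by Lemma \ref{lem:flat}. So for each $\ell$ the bounds on $r_\cM$ in (b) eventually hold. As (b) fails, Lemma \ref{lem:closed} applies. We obtain a non-flat properly embedded minimal hypersurface $\Sigma$. Its spectrum is bounded below, so its curvature is bounded, by a blow-up and \cite{SS}.

Blow-downs of $\Sigma$ are rectifiable, so the normal is nearly constant on most unit balls in $\Sigma\cap B_{5\varrho}$. As $\nabla A$ is bounded, $\int_{\Sigma\cap B_{5\varrho}}|A|^2=o(\varrho^m)$ as $\varrho\to\infty$.

On the other hand, $\Sigma$ is unstable by \cite{SS}, so $u(x,\cdot)$ grows at a positive exponential rate. By the Harnack inequality, $\log u$ increases by at least $c\varrho^2-C\varrho$ between times $1$ and $\varrho^2/2$, at every point of the intrinsic ball of radius $\varrho$. This ball has volume at least $c\varrho^m$. Testing the equation for $\log u$ with a cutoff gives $\iint_{\cM[P,\varrho]}\fe\ge c\varrho^{m+2}$ in the limit. So (c) holds for a large fixed $\varrho$.
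\end{proof}

\subsection{The growth estimate}

\begin{proposition}\label{prop:growth}
There are $R$ and $\delta_1>0$ with the following property. Let $\cM$ be a smooth flow on $[-4,0]$ with bounded geometry, and let $u\ge\max\{1,W\}$ be a bounded Jacobi field. Suppose that the origin is $\delta$-pinched on $[r/4,2]$, and that $\int_{\cM(-1)\cap\{W>\Lambda_1\}}\Phi\le\delta$. Say that $u$ has \emph{order $q$} if
\[
\int_{-2r^2}^{-r^2}\int_{B_{Rr}}u\ge r^{m+2-q}.
\]
\begin{enumerate}
\item[(a)] For every $\eps_0>0$ there is $\mu_0$ such that the following holds for each $\eta>0$, provided $\delta$ is small and then $r$ is small (depending also on $\Lambda_1$). Either $u$ has order $9$, or $\cM$ is $\eta$-close to an element of $\cK(\mu_0)$ at $(0,e^{-\sigma/2})$ for a proportion at least $1-\eps_0$ of the values $\sigma\in[0,2\log(1/r)]$.
\item[(b)] If $\delta\le\delta_1$, $r\leq r(\Lambda_1)$, and $\cM_{0,r}(-1)\notin\cU$, then $u$ has order $1+3\kappa_0$.
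\end{enumerate}
\end{proposition}
\begin{proof}
Put $\sigma=-\log\tau$, $\bar\sigma=2\log(1/r)$, and $\log U=150\Lambda\bar\sigma$. Then $0\le\tilde w\le\log2U$. Let $\Psi(\sigma)=\int\tilde w\,\Phi$. By \eqref{eq:huisken} and \eqref{eq:logu}, for $-1\le\sigma\le\sigma'\le\bar\sigma$,
\begin{equation}\label{eq:energy}
\Psi(\sigma)+\iint_{[\sigma,\sigma']}\fe\,\Phi\,dt\le\Psi(\sigma')+C\delta\bar\sigma .
\end{equation}
If $R$ is large, the region outside $B_{Rr}$ contributes a small multiple of $\bar\sigma$ to $\Psi$ near $\sigma=\bar\sigma$. Write $\Theta=\Theta(0,1)$. By Jensen's inequality,
\begin{equation}\label{eq:jensen}
\Psi(\bar\sigma-1)\ge\tfrac12\big(q+\tfrac12\kappa_0\big)\Theta\bar\sigma\quad\Longrightarrow\quad u\text{ has order }q .
\end{equation}
So we may assume that $\Psi(\bar\sigma-1)\le5\Lambda\bar\sigma$. Then \eqref{eq:energy} shows that on $[-1,\bar\sigma-1]$ we have $\iint\fe\,\Phi\le6\Lambda\bar\sigma$, and that $\{u\ge\sqrt U\}$ has Gaussian measure at most $\frac1{10}$ in each time slice.

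\emph{Step 1: $W$ is bounded on most of the flow.} For large $\Lambda_2$ let
\[
F=\big(f-C_0\log(1+u/U)+\tfrac12\log\tau-\log\Lambda_2\big)_+ .
\]
Since $W\le u$, we have $F\le\log U$, and so $\int F\Phi\le C\delta\bar\sigma+C(\Lambda_1)$ at $\sigma=0$. By \eqref{eq:huisken}, \eqref{eq:f} and \eqref{eq:logu},
\begin{equation}\label{eq:F}
\frac12\int_0^{\bar\sigma-2}\!\!\int_{\{F>0\}}\Phi\,d\sigma\le C\delta\bar\sigma+C(\Lambda_1)+C_0\iint_{\Omega}\varpi|A|^2\Phi\,dt,
\end{equation}
where $\Omega=\{F>0,\ |A|\ge c_0W,\ 0\le\sigma\le\bar\sigma-2\}$. We claim that the last integral is an arbitrarily small multiple of $\bar\sigma$ if $\Lambda_2$ is large, $\delta$ is small, and $\bar\sigma$ is large.

Fix $\eps$, let $R_1$ be given by Lemma \ref{lem:three}, and choose $r_1$ small depending on $R_1$. By \eqref{eq:band} with $k=U$ and \eqref{eq:huisken}, the set $\{u>U/R_1\}$ contributes at most $C(R_1)$.

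Next consider the points where $r_\cM>r_1\sqrt\tau/(1+|x|/\sqrt\tau)$. On $\Omega$ we have $r_\cM\le\sqrt\tau/\Lambda_2$, so these points satisfy $1+|x|/\sqrt\tau\ge r_1\Lambda_2$. Their contribution is a Gaussian tail, which is at most $\eps\bar\sigma$ for large $\Lambda_2$.

At every other point $P\in\Omega$, apply Lemma \ref{lem:three} at scale $r_\cM(P)$. The weight $\Phi$ is essentially constant on the sets that appear there.
\begin{itemize}
\item In case (a) we may replace $H$ by $2|\bV|$, because $r_1$ is small. Since $|A|\le C\min\{1/r_\cM,U\}$, such points with $r_\cM\in[\varrho,2\varrho]$ contribute at most $C(R_1)\min\{1,\varrho^2U^2\}\delta$. The sum over dyadic $\varrho\le1$ is at most $C(R_1)\delta\bar\sigma$.
\item In case (b), fix a dyadic $\varrho$ and a spatial cube of side $\varrho$, and apply the Vitali lemma to the time intervals. The tubes chosen for all cubes and all $\varrho$ have bounded overlap, since $r_\cM$ is comparable to $\varrho$ on them. These points contribute at most $C\eps\iint\fe\,\Phi$.
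\item In case (c), apply the Vitali lemma to the sets $\cM[P,\varrho]$. These points also contribute at most $C\eps\iint\fe\,\Phi$.
\end{itemize}
This proves the claim.

\emph{Step 2: proof of (a).} By Step 1 and the maximal inequality, all $\sigma$ outside a set of proportion $\eps_0$ have the following three properties: $\bar\sigma-\sigma\ge\eps_0\bar\sigma/3$; the integral $\int_\sigma^{\sigma+1}\int_{\{F>0\}}\Phi$ is at most $\frac1{10}$; and $\iint_{[\sigma-1,\sigma+\ell]}\fe\,\Phi\le C(\eps_0)(\ell+1)$ whenever $0\le \ell\le\bar\sigma-1-\sigma$.

For such $\sigma$, rescale by $e^{\sigma/2}$. In a fixed ball, during one unit of rescaled time, there is a set of definite measure on which $F=0$ and $u\le\sqrt U$. On this set $W\le C\Lambda_2$. By Lemma \ref{lem:flat}, its points with $r_\cM\le r_2(\Lambda_2)$ have total measure $O(\delta)$. So there is a point $P$ with $r_\cM(P)\ge r_2$ and $u(P)\le\sqrt U$.

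Now let $\delta\to0$ and $\bar\sigma\to\infty$, and apply Lemma \ref{lem:closed} at $P$. The limit has a component $\Sigma\in\cK(\mu_0)$, where $\mu_0$ depends only on $\eps_0$. By (S1), $\Sigma$ is the whole limit.

\emph{Step 3: proof of (b).} Take $\eps_0\ll\kappa_0$. In the present case the limits $\Sigma$ in Step 2 are non-generic. The limiting Jacobi field solves $\partial_\sigma u=(L-\frac12)u$. Let $\zeta$ be a cutoff on a large ball. By Lemma \ref{lem:K}, comparison with a Dirichlet eigenfunction, and the Harnack inequality, $\log u$ increases by at least $(\frac12+1.9\kappa_0)\ell-C$ on the support of $\zeta$ in time $\ell$. Moreover, for every $\eps>0$,
\[
\frac d{d\sigma}\int_\Sigma\zeta^2\log u\;\Phi\le(1+\eps)\int_\Sigma\zeta^2\big(|A|^2+|\nabla\log u|^2\big)\Phi+\eps^{-1}\int_\Sigma|\nabla\zeta|^2\Phi .
\]
So for a large fixed $\ell$, each $\sigma$ from Step 2 satisfies $\iint_{[\sigma,\sigma+\ell]}\fe\,\Phi\ge(\frac12+1.8\kappa_0)\Theta\ell$. Average over $\sigma$, and use \eqref{eq:energy} and \eqref{eq:jensen}.
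\end{proof}

\subsection{A random flow}\label{subsec:random}
We apply Proposition \ref{prop:growth} to the smooth approximations of Evans--Spruck \cite{ES}. To avoid choosing one subsequence for all leaves, we take a limit in law. Fix a foliation as in Theorem \ref{thm:main}, and let $Q$ range over the rational cylinders in $\RR^{n+2}\times(0,\infty)$.

\begin{proposition}\label{prop:random}
For some $\Lambda$ there is a random triple $(s,\cM,I)$ with the following properties.
\begin{enumerate}
\item[(a)] The parameter $s$ is uniformly distributed, and $\cM$ is a flow starting at $M_s$. Flows with different values of $s$ are disjoint.
\item[(b)] $\cM\times\RR$ is a limit of smooth flows $\cM_i$ of bounded geometry. These carry bounded Jacobi fields $u_i\ge\max\{1,W\}$ with $\iint_{\cM_i\cap Q}u_i\to I(Q)$ for all $Q$.
\item[(c)] The expectation of $I(Q)$ is at most $C\operatorname{vol}(Q)$.
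\end{enumerate}
\end{proposition}
\begin{proof}
Let $g$ be a smooth function that equals $s$ on $M_s$, is monotone across a slightly larger foliated collar, and is locally constant elsewhere. For $\epsilon>0$, the graph $z=(g-s)/\epsilon$ in $\RR^{n+2}$ has entropy at most some $\Lambda$, by the coarea formula. It evolves smoothly as a graph $z=(g^\epsilon-s)/\epsilon$, and $g^\epsilon$ converges locally uniformly to the level set solution $g^0$ \cite{ES}.

Differentiating in $s$ gives the Jacobi field $u=C(\epsilon^2+|\nabla g^\epsilon|^2)^{-1/2}$. By Taylor's theorem, $u\ge\max\{1,W\}$ at $t=0$ if $C=C(g)$ is large. By \eqref{eq:W} and the maximum principle this persists. The graphs foliate, so $\int_{-1}^1\iint_Qu\,ds\le C\operatorname{vol}(Q)$.

With $s$ uniformly distributed, consider the joint law of $s$, the spacetime measure of the flow, and the numbers $\iint_Qu\in[0,\infty]$. It is a probability measure on a compact metrizable space. Take a weak limit as $\epsilon\to0$. Then (c) holds, and every point of the support is a limit of approximating triples. Almost surely all $I(Q)$ are finite. Since $\nu_z=\epsilon u/C$, the limit flow then has vertical tangent planes, so it is a product $\cM\times\RR$. Finally, $\cM$ is supported in $\{g^0=s\}$.
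\end{proof}

\section{Two-dimensional shrinkers}\label{sec:surfaces}

\subsection{Ends}
Call a shrinker $\Sigma\subset\RR^3$ \emph{tame} if $\cM_\Sigma$ has, at each point $(x_0,0)$ with $x_0\ne0$, a tangent flow that is empty, or a plane or cylinder with multiplicity one.

\begin{lemma}\label{lem:tame}
A shrinker $\Sigma\subset\RR^3$ with $|A|\le C(1+|x|)$ is tame.
\end{lemma}
\begin{proof}
For $|x|\ge10$, let $D(x)$ be the intrinsic disc of radius $c/|x|$ about $x$. We have $|x|^2=|x^T|^2+4H^2$ and $2\nabla H=A(x^T)$. If $|x^T|\ge|x|/2$, then $|A|\le C(|H|+|\nabla H|/|x|)$, because $\Sigma$ is a surface. Otherwise $|A|\le C|x|\le C|H|$. Interior estimates for $LH=H$ therefore give
\begin{equation}\label{eq:AH}
|A|^2(x)\le C\avg_{D(x)}H^2 .
\end{equation}

Next, $f$ grows at most polynomially. Indeed, where $W\gg|x|$, the quantity $1/W$ is comparable to the gap between two graphs, so it changes by a bounded factor across $D(x)$. Every component of $\Sigma\cap \overline{B_\varrho}$ contains a local minimum of $|x|$, which lies in $\overline{B_2}$. By the area bound, $x$ is thus joined to $B_{10}$ by a chain of polynomially many discs.

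Center $\Phi$ and $\bV$ at $(x_0,0)$, and suppose that the density there is positive. The region $|x|\le|x_0|/2$ contributes exponentially small errors as $\tau\to0$. Elsewhere $\Phi$ is essentially constant on the dilated discs, and \eqref{eq:AH} gives
\[
|A|^2\le C\avg|\bV|^2+C\tau^{-1}\big(1+|x-x_0|^2/\tau\big)\qquad\text{on }\cM_\Sigma .
\]
So on each dyadic time interval $\iint|A|^2\Phi$ is bounded. Moreover, the part of this integral over $\{\sqrt\tau|A|\ge c_0\Lambda_2\}$ is at most $C\iint|\bV|^2\Phi$ plus a term that tends to zero as $\Lambda_2\to\infty$.

Now argue as for \eqref{eq:F}, with $F=(f+\frac12\log\tau-\log\Lambda_2)_+$. We find that $\{F>0\}$ has small Gaussian measure at most scales. By Lemma \ref{lem:flat}, some tangent flow at $(x_0,0)$ has a regular point. This tangent flow splits off the line $\RR x_0$, so the regular component is $\Gamma\times\RR$ for a curve $\Gamma$. The cutoffs from Step 2 of Lemma \ref{lem:closed} show that $\Gamma$ has no endpoint. So $\Gamma$ is a line or a circle, and by (S1) $\Gamma\times\RR$ is the whole tangent flow.
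\end{proof}

Let $\sS_g$ be the set of non-generic shrinkers in $\RR^3$ of genus at most $g$.

\begin{proposition}\label{prop:Sg}
The set $\sS_g$ is compact, and it is open in the space of shrinkers. Its elements are tame, each has bounded curvature, and $1/r_\cM\le C_g(1+|x|)$ on all of them. For every $\mu_0$ there is $g$ such that $\sS_g$ contains all non-generic surfaces in $\cK(\mu_0)$.
\end{proposition}
\begin{proof}
Compactness follows from \cite{CM2} and (S3). A shrinker of finite genus has finitely many ends, each asymptotic to a regular cone or a cylinder \cite{Wa,SW}. So its curvature is bounded, and it is tame by Lemma \ref{lem:tame}.

Let shrinkers $\Sigma_i$ converge to a tame $\Sigma$, and let $x_i\in\Sigma_i$ tend to infinity. After dilation by $1/|x_i|$, Theorem \ref{thm:BL}(b) applies at the points $(x_i,-1)$. If $|x_i|\,r_\cM(x_i,-1)\to0$, the blow-up at the regularity scale is static and is not a plane, which is impossible. This gives the bound on $1/r_\cM$.

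Suppose in addition that $x_i$ is a critical point of $|x|$. Then $|H|(x_i)=|x_i|/2$. The blow-up at scale $1/|x_i|$ is a translating convex model, that is, the bowl. This is strictly convex, so $\nabla^2|x|^2=2\operatorname{Id}-4HA$ is negative definite at $x_i$. Hence, outside a fixed ball, the only critical points of $|x|$ on $\Sigma_i$ are nondegenerate maxima, and these do not change the genus.

So a tame shrinker has finite genus, and all nearby shrinkers have the same genus. This proves openness. The last claim now follows from Lemmas \ref{lem:K} and \ref{lem:tame}.
\end{proof}

Fix $\sS=\sS_g$ from now on, and write $a(\Sigma)=-2\mu(\Sigma)\geq2+4\kappa_0$.

\subsection{A Liouville theorem}
Call a flow \emph{standard} if it is a multiplicity-one hyperplane, a convex model, or a translate of $\cM_{\Sigma\times\RR^3}$ with $\Sigma\in\sS$. By Theorem \ref{thm:BL} and Proposition \ref{prop:Sg}, nonempty limits of standard flows are standard.

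\begin{lemma}\label{lem:liouville}
Let $\cN$ be a standard flow that is regular for $t\le t_0$, and let $T\in(t_0,\infty]$. Assume that $T<\infty$ if $\cN$ is a hyperplane, and that $T$ is the singular time if $\cN$ is a translate of $\cM_{\Sigma\times\RR^3}$. Let $K\ge12$, and in the last case let also $K>a(\Sigma)$. Put
\[
\fr=\min\{r_\cN,\tfrac12\sqrt{T-t}\},\qquad\bar\omega=C\fr^{1-K}(T-t)^{-K/4},
\]
where the last factor is omitted if $T=\infty$.
\begin{enumerate}
\item[(a)] If $w$ is upper semicontinuous on $\{t\le t_0\}$, $0\le w\le\bar\omega$, and $Jw\le0$ in the viscosity sense, then $w=0$.
\item[(b)] Let $\cN'$ be standard. If $\dist(\cdot,\cN'(t))\le\bar\omega$ at all points of $\cN$ with $t<t_0$ and $\bar\omega<\fr$, then $\cN'=\cN$.
\end{enumerate}
\end{lemma}
\begin{proof}
On a hyperplane or on $\cM_{\Sigma\times\RR^3}$, the function $\bar\omega$ decays faster as $t\to-\infty$ than the top eigenmode. So (a) follows by comparison with the linear evolution, and (b) is clear. Let $\cN$ be a convex model. Note that $\fr$ is bounded below for $t\le t_0$.

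Suppose that $T<\infty$, so that $\bar\omega=O(|t|^{-3})$. Choose the origin inside $\cN(t_0)$. For $t_1\ll t_0$, the Jacobi field $\langle x,\nu\rangle+2(t-t_1)H$ is at least $c>0$ at time $t_1$, and it is $O(|t_1|)$ at any fixed point. So $w=O(|t_1|^{-2})$ there, which gives (a). In (b), $\cN'(t_1)$ lies between the dilates of $\cN(t_1)$ by the factors $1\pm C|t_1|^{-3}$. Flow these dilates forward and let $t_1\to-\infty$.

Suppose that $T=\infty$. In (a) let $h=w/H$. In (b), $\cN'$ is also a convex model, and we let $h$ be the absolute difference of the two arrival times. In both cases $h\to0$ uniformly as $H\to0$. Suppose that $\sup h>0$. This supremum is approached at points where $H$ is bounded above and below. Translate these points to the origin and pass to a limit, in which the hypotheses persist. The limits are convex models and sweep out space, so $\sup h$ is finite and is attained. The strong maximum principle, applied to a multiple of $H$ in (a) and to a time translate in (b), shows that $h$ is constant at earlier times. This is impossible, since $\inf H=0$.
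\end{proof}

\subsection{The spectrum}
Write $\bp$ for the spatial position. On the regular part of a flow, for $t<0$, define
\[
\fr=\min\{r_\cM,\tfrac12\sqrt\tau\},\qquad\Xi=\Big(1+\frac{|\bp|}{\sqrt\tau}\Big)^2\frac{\sqrt\tau}\fr,\qquad\omega_k=\fr\,\Xi^{kK}\tau^{K/4}\quad(k\geq1).
\]
These weights have the following property.
\begin{equation}\label{eq:far}
\parbox{0.85\linewidth}{Blow up at points $P_i$ with $|\bp|/\sqrt\tau\to\infty$, at scale $\fr(P_i)$. Then in the past of $P_i$, the limit of $\omega_k/\omega_k(P_i)$ is bounded by the weight $\bar\omega$ of Lemma \ref{lem:liouville}, with $kK$ in place of $K$.}
\end{equation}

\begin{lemma}\label{lem:spectrum}
As $\varrho\to\infty$, $\mu(\Sigma\setminus B_\varrho)\to\infty$ uniformly in $\Sigma\in\sS$.
\end{lemma}
\begin{proof}
Otherwise there are first Dirichlet eigenfunctions on compact domains in $\Sigma_i\setminus B_i$ whose eigenvalues $\mu_i$ are bounded above. Extended by zero, they define subsolutions $w_i\geq0$ of $J$ on $\cM_{\Sigma_i}$. Along dilation orbits, $w_i/\omega_1$ is proportional to $\tau^{\mu_i-K/4}$. For large $K$, its maximum over $\{\tau\ge1\}$ is therefore attained at $\tau=1$. Blow up there. Theorem \ref{thm:BL}(b), \eqref{eq:far} and Lemma \ref{lem:liouville}(a) give a contradiction.
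\end{proof}

Hence $L$ has discrete spectrum on $\Sigma\times\RR^3$, and its eigenvalues and its normalized ground state $\varphi>0$ depend continuously on $\Sigma\in\sS$. In particular $a$ is bounded on $\sS$. We write $|v|$ for the Gaussian $L^2$ norm.

For $\gamma\in(0,1)$ let $\sfS=\gamma^{-2L}$. If $w$ is a Jacobi field of polynomial growth on $\cM_{\Sigma\times\RR^3}$ and $v=w(\cdot,-1)$, then $\sfS v=\gamma^{-1}w(\gamma\,\cdot,-\gamma^2)$. For some $\kappa_1=\kappa_1(\sS)>0$,
\begin{equation}\label{eq:gap}
\sfS\varphi=\gamma^{-a}\varphi,\qquad|\sfS v|\le\gamma^{-a+\kappa_1}|v|\quad\text{for }v\perp\varphi .
\end{equation}
Translations of $\RR^3$ and of time generate the $\sfS$-invariant space $\cG=\operatorname{span}\{\nu_1,\nu_2,\nu_3,H\}$, which is orthogonal to $\varphi$. These four functions are independent, because $\Sigma$ does not split off a line.

\section{Linear estimates near $\Sigma\times\RR^3$}\label{sec:linear}

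Fix an integer $N\geq2$ and a large $K$, and let $1\le k\le N$. From now on, constants $C$ may depend on $\sS,N,K$ but \emph{not} on $\gamma$. Constants $C_\gamma$ may also depend on $\gamma$.

For a function $w$ on the regular part of a flow $\cM$, put
\[
\|w\|_k=\sup_{-2\le t\le-1}\frac{|w|}{\fr\,\Xi^{kK}} .
\]
For a second flow $\cM'$, let $\bd(\cM,\cM')$ be the infimum of those $\sfn>0$ such that $\dist(\cdot,\cM'(t))\le\sfn\fr\,\Xi^K$ at all regular points of $\cM$ with $-2\le t\le-1$ and $\sfn\,\Xi^K\le1$. Define $\|w\|_k'$ and $\bd'$ in the same way using the times $-3\gamma^2\le t\le-\gamma^2/2$. These control the norms at the next scale, even after a small change of center.

\begin{definition}
Flows $\cM_i$ \emph{converge tamely} to $\cM_{\Sigma\times\RR^3}$, with radii $\ell_i\to\infty$, if they converge to it on $[-2,0)$ and the following holds. Let $P_i\in B_{\ell_i}\times[-\frac32,0)$ have times bounded away from $0$, and let $r_i\le1$. Then every nonempty limit of $(\cM_i)_{P_i,r_i}$ agrees with a standard flow at the times corresponding to $[-2,0)$. If this flow is a translate of some $\cM_{\Sigma'\times\RR^3}$, its singular time corresponds to $t=0$.
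\end{definition}

The next lemma says that a solution is controlled by its values on a compact core, in spite of the singularities further out. Related comparisons of nearby cylindrical flows appear in \cite{BL,DHS}.

\begin{lemma}\label{lem:weighted}
There are $C$ and $R_2$ such that the following holds for every $\gamma$, all tamely convergent sequences $\cM_i,\cM_i'$, and all large $i$. Work on $\cM_i\cap\{-2\le t\le-\gamma^2/2\}$, and let $\Omega$ be the union of $\{t\le-1\}$ and the core $\{|\bp|\le R_2\sqrt\tau\}$.
\begin{enumerate}
\item[(a)] Suppose that $w/\omega_k$ is bounded, and that $|w|\le\omega_k$ on $\Omega\cup\{|\bp|\ge\ell_i\}$. Suppose that near each point where $|w|>\omega_k$, the function $w$ is smooth and $\fr^2|Jw|\le\omega_k$. Then $|w|\le C\omega_k$.
\item[(b)] Let $\sfn\ge\ell_i^{-K}$. Suppose that $\dist(\cdot,\cM_i'(t))\le\sfn\omega_1$ on $\Omega\cap\{\sfn\omega_1\le\fr\}$. Then $\dist(\cdot,\cM_i'(t))\le C\sfn\omega_1$ on $\{C\sfn\omega_1\le\fr\}$.
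\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that the lemma fails with $C=R_2=j$ for every $j$. For each $j$, choose a counterexample so far along its sequence that all the blow-ups below are standard.

(a) Choose $P_j$ where $|w|/\omega_k$ is at least half its supremum. This point lies in $B_{\ell_i}$ and outside $\Omega$. Rescale by $\fr(P_j)$, and take the upper relaxed limit of $|w|/|w(P_j)|$. This is a nonzero viscosity subsolution of $J$. If the region $\{t\le-1\}$ is visible in the limit, the subsolution vanishes in its interior, and we extend it by zero to the past. This contradicts \eqref{eq:far} and Lemma \ref{lem:liouville}(a).

(b) The set $\{j\sfn\omega_1\le\fr\}$ is compact. It lies in $B_{\ell_i}$, because $\sfn\ge\ell_i^{-K}$. Let $P_j$ be an earliest point in the closure of the subset where the conclusion fails. Rescale both flows by $\fr(P_j)$, and call the limits $\cN,\cN'$. Let $h\in[0,1]$ be the limit of $j\sfn\omega_1/\fr$ at $P_j$.

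We claim that $\cN'=\cN$. If $h=0$, or if $\Omega$ is visible in the limit, then $\cN'$ contains an open piece of $\cN$ in the past of $P_j$, and the claim follows. Otherwise it follows from \eqref{eq:far} and Lemma \ref{lem:liouville}(b).

So near $P_j$ the second flow is the graph of a function $d_j=o(\fr)$ over the first. By continuity $|d_j(P_j)|\geq j\sfn\omega_1(P_j)$. Hence $h=0$ and $P_j\notin\Omega$. Now $d_j/d_j(P_j)$ converges to a nonzero Jacobi field, and we conclude as in (a).
\end{proof}

\begin{proposition}\label{prop:step}
Fix a small $\gamma$, and let $\cM_i,\cM_i'$ converge tamely to $\cM_{\Sigma\times\RR^3}$.
\begin{enumerate}
\item[(a)] Let $\|w_i\|_k\le1$, with each $w_i/\omega_k$ bounded. Suppose that near every point with $t\ge-\frac32$, either $|w_i|\le o(1)\omega_k$, or $|\bp|<\ell_i$ and $\fr^2|Jw_i|\le o(1)\omega_k$. Suppose that the second alternative holds on compact sets. Then $|w_i|\le C_\gamma\omega_k$, and $w_i$ subconverges to a Jacobi field. Its value $v$ at $t=-1$ satisfies $|v|\le C$ and
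\begin{equation}\label{eq:step}
\limsup_i\|w_i\|_k'\le C\big(\gamma^{K/2}+|\sfS v|\big).
\end{equation}
\item[(b)] Let $\sfn_i\to0$ with $\sfn_i\ge\max\{\bd(\cM_i,\cM_i'),\ell_i^{-K}\}$. Let $d_i$ be the graph function of $\cM_i'$ over $\cM_i$. Then $d_i/\sfn_i$ subconverges in the same way, and \eqref{eq:step} holds with $\bd'(\cM_i,\cM_i')/\sfn_i$ on the left.
\item[(c)] If $v\ge0$ in (a) or (b), then $|\sfS v|\le C(\gamma^{K/2}+\inf_{B_{10}}\sfS v)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $h_i$ be the supremum of $|w_i|/\omega_k$ on the core. By Lemma \ref{lem:weighted}, $|w_i|\le C(1+h_i)\omega_k$. If $h_i\to\infty$, then $w_i/h_i$ converges to a nonzero Jacobi field of polynomial growth with zero initial data, which is impossible. So $w_i$ subconverges to a Jacobi field $w$ of polynomial growth.

The Gaussian norm of $\tau^{-1/2}w(\sqrt\tau\,\cdot,-\tau)$ is a log-convex function of $\log\tau$. Hence its product with $\tau^{-K/4}$ is largest at an end of the time interval. By interior estimates, $\lim h_i\le C(1+\gamma^{-K/2}|\sfS v|)$. This proves (a), and (b) is proved in the same way.

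For (c), rescale $w$ at $t=-2\gamma^2$. Its norm there is at least $|\sfS v|/C$. By \eqref{eq:step}, the part outside a large fixed ball has norm at most a small multiple of $\gamma^{K/2}+|\sfS v|$. The part inside is bounded by the Harnack inequality.
\end{proof}

\section{Charts along the spine}\label{sec:charts}

\subsection{Setup}
In this section $n=5$, and $\bp=(x,y)\in\RR^3\times\RR^3$. Fix $\kappa\in(0,\frac12)$. Choose $b$ with $a\le b-1$ on $\sS$, and put $\alpha=1/(b-1)$. Then choose $N\ge(b+1)/\kappa$ and $K\ge100b/(\alpha\kappa)$. The remaining constants are chosen in the order
\[
1\gg\theta\gg\gamma\gg\eps\gg\eta\gg\bar E\gg1/k_0\gg\delta .
\]
Limits and $o(1)$ refer to an arbitrary sequence of configurations in which $\theta$ and $\gamma$ are fixed and the later constants tend to zero, each sufficiently fast relative to those before it. A statement that holds eventually along every such sequence holds for a suitable fixed choice of the constants.

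We consider pairs $(\cM,X)$, where $X=(x_X,y_X,t_X)$ is a non-generic singular point, and a scale $r_0$ such that
\begin{equation}\label{eq:standing}
\Theta(X',r)\le\Theta(X)+\delta\qquad\text{for all }X'\in P_{r_0/\delta}(X)\text{ and }r\le r_0/\delta .
\end{equation}
Thus for $r\le r_0$ the flow $\cM_{X,r}$ is as close to self-similar as we wish.

\begin{definition}
A \emph{chart} consists of a scale $r$, a ball $B=B_\rho(y_*)\subset\RR^3$ with $\rho\ge r$, a shrinker $\Sigma\in\sS$, and a map $Y(y)=(\xi(y),y,T(y))$ into spacetime, where $\xi$ and $T$ are polynomials of degree less than $N$. We write
\[
E=r/\rho,\qquad z=(y-y_*)/\rho,\qquad\beta=E^{-\alpha}\,\nabla T/r,\qquad\cM^y=\cM_{Y(y),r}.
\]
Near a regular point of $\cM^y$, write $\cM^{y'}$ as a normal graph over $\cM^y$. Let $w_k^y$ be the $k$-th derivative of the graph function with respect to the $z$-coordinate of $y'$, at $y'=y$. The chart \emph{fits} $(\cM,X)$ if the following hold.
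\begin{enumerate}
\item[(F1)] $\cM$ is $\eta$-close to $\Sigma\times\RR^3$ at $(X,r)$. Moreover $y_X\in B$, $|x_X-\xi(y_X)|\le\eps r$, and $|t_X-T(y_X)|\le\eps r^2$.
\item[(F2)] For all $y\in3B$, we have $\bd(\cM_{\Sigma\times\RR^3},\cM^y)\le\eps$ and $\|w_k^y\|_k\le\eps$ for $1\le k\le N$.
\item[(F3)] On $3B$ we have $|\beta|\le2$ and $|\nabla\xi|\le\bar E^{1/2}$.
\end{enumerate}
A \emph{chain} is a sequence of charts, indexed from $0$, with $\rho_0=r_0$ and
\[
r_{j+1}=\gamma r_j,\qquad\gamma^b\le\rho_{j+1}/\rho_j\le\gamma^\kappa,\qquad3B_{j+1}\subset2B_j,
\]
such that $|\xi_{j+1}-\xi_j|\le C_\gamma\eps r_j$ and $|T_{j+1}-T_j|\le C_\gamma\eps r_j^2$ on $3B_{j+1}$. It fits $(\cM,X)$ if all its charts do. It is \emph{fine} if its last chart has $E\le\bar E^{\kappa/2}$.
\end{definition}

Unindexed quantities refer to the last chart. The bound on $\beta$ keeps the singular times at nearby points of the spine away from the region that we analyze.

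\begin{lemma}\label{lem:charttame}
If a chart fits $(\cM,X)$ and $y\in3B$, then $\cM^y\to\cM_{\Sigma\times\RR^3}$ on $[-2,0)$. If it is the last chart of a fine chain that fits, and $y\in2B$, then the convergence is tame with radii $\ell=E^{-\alpha/2}$.
\end{lemma}
\begin{proof}
By (F2), the support of the limit contains the model for $t\in[-2,-1]$. By the lower density bound and integrality, the limit has multiplicity at least one on the model. By \eqref{eq:standing} and (F1), its Gaussian area is at most that of the model. So the two agree on $[-2,-1]$. They agree afterwards because the model has bounded geometry.

Now take a point of $\cM^y$ in $B_\ell$, and let $(x',y',t')$ be its original coordinates. Then $y'\in3B$, and $|T(y')-T(y)|\le2E^{\alpha}\ell r^2=o(r^2)$. If $|x'-\xi(y')|=O(r)$, apply the first assertion at $y'$.

Otherwise choose $k$ with $r_{k+1}<|x'-\xi(y')|\le r_k$. This is possible because $\ell r\ll\rho\le r_0$. Apply the first assertion to the $k$-th chart at $y'$. In that chart our point converges to $(x_0,0,0)$ with $x_0\ne0$. As the cross-section is tame, Theorem \ref{thm:BL}(b) applies.
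\end{proof}

The cross-section may change slowly from scale to scale. The next lemma shows that it cannot leave $\sS$.

\begin{lemma}\label{lem:net}
There is a finite set $\sS'\subset\sS$, depending only on $\eta$, with the following property. If a fine chain fits $(\cM,X)$, then for some $\Sigma'\in\sS'$ the flow $\cM$ is $\eta$-close to $\Sigma'\times\RR^3$ at $(X,\gamma^ir)$ for all $0\le i\le k_0$.
\end{lemma}
\begin{proof}
Fix small $\eps$ and $\eta$, and let $\bar E,\delta\to0$. The limit of $\cM_{X,r}$ is self-similar. It has no singular point with $t<0$. Indeed, a tangent flow at such a point would be a static cone other than a multiplicity-one hyperplane. For small $\eps$, this contradicts Lemma \ref{lem:charttame} by a diagonal argument.

The derivative of the graph function in a direction $e\in\RR^3$ is
\begin{equation}\label{eq:w1}
w_1^y(e)=-E^{-1}\big(\langle\nu,(\partial_e\xi,e)\rangle+H\,\partial_eT/r\big).
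\end{equation}
By (F2) and (F3), the limit is therefore invariant in $y$. Its cross-section is a shrinker close to $\Sigma$, so it belongs to $\sS$ by Proposition \ref{prop:Sg}. Take $\sS'$ to be a sufficiently fine net in $\sS$, and use $\delta\ll1/k_0$.
\end{proof}

When we extend a chain, we use such a $\Sigma'$ as the new cross-section. Since $\eta\ll\eps$, this changes the first inequality in (F2) by $o(\eps)$.

\subsection{Extending a chain}
Let a fine chain fit $(\cM,X)$, and let $y\in2B$. The derivatives of $\xi/r$, $y/r$ and $T/r^2$ with respect to $z$ are $O(1/E)$. Hence, at every regular point,
\begin{equation}\label{eq:trivial}
|w_k^y|\le C\fr\,(E\fr^2)^{-k}.
\end{equation}
Since $K\alpha\geq2$, this gives $|w_k^y|=o(\eps)\omega_k$ on $\{|\bp|\ge\ell\}$.

Differentiate the equation of the graph $k$ times. We find that $\fr Jw_k^y$ is bounded by products of at least two factors $\fr^{p-1}|\nabla^pw^y_{k_i}|$ with $\sum k_i=k$. By induction on $k$, using interior estimates and Proposition \ref{prop:step}, we get $\fr^2|Jw_k^y|\le C_\gamma\eps^2\omega_k$. So Proposition \ref{prop:step}(a) applies to every $w_k^y/\eps$.

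Consider the graph function of $\cM^y(-1)$ over $\Sigma\times\RR^3$, divided by $\eps$. It converges to a function $v(z)$ with values in Gaussian $L^2$, and $w_k^y/\eps\to\partial^kv(z)$ for $k<N$. Let $z_X$ be the limiting $z$-coordinate of $y_X$. By (F1), (F2) and $\eta\ll\eps$,
\begin{equation}\label{eq:v}
\|v\|_{C^{N-1,1}(B_2)}\le C,\qquad v(z_X)\in\cG .
\end{equation}

Fix $z_0$ with $|z_0-z_X|\le\gamma^\kappa$. Write the Taylor polynomial of degree $N-1$ of $\sfS v$ at $z_0$ as
\[
\bg(z)+\bc(z)\varphi+\be(z),\qquad\bg\in\cG,\quad\bc\in\RR,\quad\be\perp\cG\oplus\RR\varphi .
\]
On $B_{10\gamma^\kappa}(z_0)$, the Taylor remainder and its scaled derivatives are $O(\gamma^{\kappa N-a})=O(\gamma)$.

Let $B'$ be a ball of radius $h\rho$ that contains $y_X$, where $\gamma^b\le h\le\gamma^\kappa$. We define a new chart on $B'$, with scale $\gamma r$. Its map $Y'$ is obtained by adding to $(\xi,T)$ the polynomial translation that changes the graph function at the new scale by $-\eps\bg(z)$, to first order. This extends the chain. It changes $\nabla\xi$ by at most $E$, and
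\begin{equation}\label{eq:beta}
E'=\gamma E/h,\qquad\beta'=\gamma^{-1}(h/\gamma)^\alpha\big(\beta+O(E^{1-\alpha})\big).
\end{equation}
In all our constructions, the values of $E$ at which $Y$ is modified add up to at most $C_\gamma\bar E$. So the bound on $\nabla\xi$ in (F3) will always hold with room to spare, and we do not mention it again.

\begin{lemma}\label{lem:extend}
If $|\be|\le10\theta$ and $h|\nabla\bc|\le10\theta$ on $3B'$, then the new chart satisfies (F1) and (F2).
\end{lemma}
\begin{proof}
By \eqref{eq:v}, $\bc(z_X)=O(\gamma)$. By Markov's inequality for polynomials, $h^k|\partial^k(\sfS v-\bg)|\le C\theta$ on $3B'$ for $0\le k<N$. Any limit $v_N$ of $w_N^y/\eps$ satisfies $h^N|\sfS v_N|\le C\gamma$.

Measured in the old units, the new $k$-th derivative is $h^k(w_k^y+j_k)+O(C_\gamma\eps^2\omega_k)$. Here $j_k$ is the Jacobi field of a spacetime translation, $\|j_k\|_k\le C\gamma^{-a}\eps$, and $j_N=0$. Apply Proposition \ref{prop:step}(a) to $w_k^y+j_k$. The new norm is at most $C\eps(\gamma^{K/2-a}+\theta)\le\eps/2$.

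In the same way, apply Proposition \ref{prop:step}(b) to the translated model and $\cM^y$. This gives the bound on $\bd$. Finally, the offset of $X$ from $Y'(y_X)$ corresponds to $\eps(\sfS v-\bg)(z_X)=O(\gamma\eps)$.
\end{proof}

\subsection{Two constraints at a singular point}

\begin{lemma}\label{lem:critical}
Let a chain with $E\le\gamma^{-b}\bar E$ and $|\beta|\le1$ on $3B$ fit $(\cM,X)$. Then
\begin{enumerate}
\item[(a)] $\beta(y_X)=o(1)$, and
\item[(b)] $|\langle\partial v(z_X),\varphi\rangle|\le\frac32\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose first that $E\ge\bar E$. On compact sets, the flow is self-similar about $X$ up to an error $o(\eps E)$. By \eqref{eq:w1}, the limit of $w_1^{y_X}/\eps$ is then a sum of two Jacobi fields, homogeneous of degrees $0$ and $-1$. Each is finite and has polynomial growth, because their sum obeys such a bound at two different times. They correspond to the eigenvalues $\frac12$ and $1$ of $L$, so $\partial v(z_X)\perp\varphi$. As $H\not\equiv0$, the finiteness of the second field gives $|\nabla T(y_X)|/r=O(\eps E)$. So $\beta(y_X)=o(1)$.

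For smaller $E$, we extend the chain until $E\ge\bar E$.

(a) At each step take $z_0=z_X$, center $B'$ at $y_X$, and let $h=\gamma^b$. Then $|\be|$ and $h|\nabla\bc|$ are $O(\gamma^{b-a})$, so Lemma \ref{lem:extend} applies. The number $E$ increases geometrically. By the choice of $\alpha$, the factor in \eqref{eq:beta} is exactly $1$. So over all the steps $\beta$ changes by $o(1)$. Hence (F3) persists, and (a) follows from the first paragraph.

(b) Let $\pi$ be the size of the pairing of $w_1^{y_X}/\eps$ with $\varphi$ over a large fixed ball at $t=-1$. Choose this ball so that, in the limit, $\pi$ is within $\theta/10$ of $p=|\langle\partial v(z_X),\varphi\rangle|$. It suffices to prove that $\pi\le\theta$.

Suppose that $\pi>\theta$. Take $z_0=z_X$, center $B'$ at $y_X$, and let $h=5\theta\gamma^a/p$. Then $\gamma^b\le h\le6\gamma^a$. By \eqref{eq:gap} and \eqref{eq:v}, on $3B'$ we have
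\[
h|\nabla\bc|=5\theta+O(\gamma^a),\qquad|\be|=O(\gamma^{\kappa_1}).
\]
By (a) and \eqref{eq:beta}, $|\beta'|\le C\gamma^{a-2}\le1$. So the new chart fits, and it has $\pi>\theta$ and $E'\ge2E$. Repeat this until $E\ge\bar E$. The result contradicts the first paragraph.
\end{proof}

\subsection{Comparing two leaves}

\begin{lemma}\label{lem:twoleaves}
Let a chain with $E\le\bar E$ fit both $(\cM,X)$ and $(\cM',X')$, where $\cM$ and $\cM'$ are disjoint. Then $v'(z)-v(z)=c\varphi$ for a constant $c$ that does not depend on $z$.
\end{lemma}
\begin{proof}
Let $j$ be the last index. Write $E_j=\gamma^q$, so that $q\to\infty$. If $0\le j-k\le(1+\frac\kappa2)q$, then
\[
E_k\le\gamma^{q-(1-\kappa)(j-k)}\le E_j^{\kappa/2}.
\]
Since $E_0=1$, all these indices $k$ are positive, and the chain up to $k$ is fine.

Fix $y\in2B_j$ and work in the $k$-th chart. Let $a_k=a(\Sigma_k)$ and $\sfn_k=\bd(\cM^y,\cM'^y)$. Let $\sfm_k$ be the distance from $\cM^y(-1)\cap B_{10}$ to $\cM'^y(-1)$. Where $\cM'^y$ is a small graph over $\cM^y$ at scale $\fr$, let $D$ be the difference of the fields $w_1^y$ of the two flows at corresponding points. Elsewhere let $D=0$. Put $\sfD_k=\|D\|_2$ and $\sff=E_j^{\alpha\kappa K/4}$. Note that $\sff\ge\ell_k^{-K}$. We claim that
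\begin{align}
\sfm_{k+1}&\ge C^{-1}\gamma^{-a_k}\sfm_k,\label{eq:r1}\\
\sfn_{k+1}&\le C\gamma^{K/2}(\sfn_k+\sff)+C\sfm_{k+1},\label{eq:r2}\\
\sfD_{k+1}&\le\frac{\rho_{k+1}}{\rho_k}\Big(C\gamma^{-a_k}\sfD_k+C_\gamma\eps(\sfn_k+\sff)\Big),\label{eq:r3}\\
\sfD_{k+1}&\le C_\gamma(\sfn_k+\sff)/E_{k+1}.\label{eq:r4}
\end{align}

On arbitrarily large compact sets, the graph function between the two flows has a sign, and it solves a linear equation that converges to the Jacobi equation. Compare it with the evolution of the characteristic function of $B_{10}$, and use \eqref{eq:gap}. This gives \eqref{eq:r1}. Parts (b) and (c) of Proposition \ref{prop:step} give \eqref{eq:r2}.

Write $\sfn=\sfn_k+\sff$. By Lemma \ref{lem:weighted}(b) and tameness, the two flows are graphs over one another wherever $C_\gamma\sfn\,\Xi^K\le1$. There the graph function and its scaled derivatives are at most $C_\gamma\sfn\fr\,\Xi^K$. Subtracting the two Jacobi equations gives $\fr^2|JD|\le C_\gamma\eps\sfn\omega_2$ on this region. On its complement, $|D|\le C_\gamma\eps\omega_1\le C_\gamma\eps\sfn\omega_2$. The change from $Y_k$ to $Y_{k+1}$ alters $D$ by a term of the same size. If \eqref{eq:r3} failed with constants $C_\gamma\to\infty$, we could divide $D$ by $\sfD_k+C_\gamma^{1/2}\eps\sfn$ and contradict Proposition \ref{prop:step}(a). Finally, \eqref{eq:r4} follows from \eqref{eq:w1} and the bound on the graph function. This proves the claim.

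Let $G_k=\prod_{i=k}^{j-1}C\gamma^{a_i}$. It increases with $k$, and $G_k\ge E_j^{2b}$. By (F2) we have $\sfm_j\le C\eps$, so \eqref{eq:r1} gives $\sfm_k\le C\eps G_k$. Iterate \eqref{eq:r2} from the first index of our range, where $\sfn_k\le1$. After $\kappa q/5$ steps, the initial value contributes at most $E_j^{\kappa K/20}$. By the choice of $K$,
\begin{equation}\label{eq:nk}
\sfn_k+\sff\le C\eps G_k\qquad\text{for }0\le j-k\le(1+\tfrac\kappa4)q+2 .
\end{equation}

Let $k_1=j-\lceil(1+\frac\kappa4)q\rceil$. Then $\rho_j/r_{k_1}\le\gamma^{\kappa q/4}$. Use \eqref{eq:r4} at $k_1$ and then iterate \eqref{eq:r3}. This gives
\[
\sfD_j\le C_\gamma\eps\,C^{2q}\gamma^{\kappa q/4}+C_\gamma\eps^2\sum_{i\geq0}(C\gamma^\kappa)^i=o(\eps).
\]
Hence $\partial(v'-v)=0$.

Finally, fix $l$. The last $l+1$ cross-sections have the same limit. By \eqref{eq:nk}, $v'-v=\sfS^l\tilde v$ for some $\tilde v$ with $|\tilde v|\le C(C\gamma^a)^l$. By \eqref{eq:gap}, the component of $v'-v$ orthogonal to $\varphi$ is at most $C(C\gamma^{\kappa_1})^l$. Let $l\to\infty$.
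\end{proof}

\subsection{Subdivision}
We can now prove the central estimate. Its exponent is $2$, although the spine has dimension $3$.

\begin{proposition}\label{prop:subdivide}
Let a chain with $E\le\bar E$ and $|\beta|\le1$ fit every member of a class of pairs. Suppose that one cross-section serves for all members at the next scale, and that the flow of some member is disjoint from the flows of all the others. Then the class is a finite union of subclasses, each fitted by a one-step extension of the chain with $|\beta'|\le1$, and the new radii satisfy
\[
\sum(\rho')^2\le\gamma^{-2\kappa}\rho^2 .
\]
\end{proposition}
\begin{proof}
Argue along a sequence of classes. Let $v$ be the limit function of the distinguished member, and let $\beta$ also denote the limit of the polynomials $\beta$. Let $Z$ be the set of all limits $z_X$ of sequences of members.

Cover the unit ball by $C\gamma^{-3\kappa}$ cubes of diameter $\gamma^\kappa$. Fix one of them, and form $\bg,\bc,\be$ at its center. By Lemma \ref{lem:twoleaves}, any other sequence of members gives the same $\bg$, $\be$ and $\nabla\bc$. Consider the polynomial with values in a Hilbert space
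\[
\bq_h=(\be,\;h\nabla\bc,\;\gamma^{-2}\beta).
\]
To a dyadic subcube of diameter $h\geq\gamma^b$ attach the concentric ball $B'$ of radius $h$. Call the subcube \emph{good} if $|\bq_h|\le10\theta$ on $3B'$. By Lemma \ref{lem:extend} and \eqref{eq:beta}, the chart on a good cube has $|\beta'|\le1$, and it eventually fits all members that lie near this cube.

Let $z\in Z$. By \eqref{eq:v} and Lemma \ref{lem:critical}(a), we have $\be(z)=O(\gamma)$ and $\beta(z)=0$. So any cube that contains $z$ and has diameter comparable to $\gamma^b$ is good. Select a largest good cube containing $z$, and let $h$ be its diameter. Lemma \ref{lem:critical}(b), applied to the new chart, gives $h|\nabla\bc(z)|\le2\theta$. If $h<\gamma^\kappa$, then the parent cube is not good. In that case
\begin{equation}\label{eq:dip}
|\bq_{2h}(z)|\le5\theta,\qquad\sup_{B_{10h}(z)}|\bq_{2h}|>10\theta .
\end{equation}

We count the cubes of diameter $h$ for which this can happen. Let $\Pi=|\bq_{2h}|^2$, a real polynomial of degree less than $2N$. By \eqref{eq:dip} and the equivalence of norms on polynomials, $|\nabla\Pi|\ge c\Pi/h$ on a definite fraction of $B_{10h}(z)$. On a coordinate line, $|\Pi'/\Pi|$ is at most $2N$ divided by the distance to the nearest complex root. So the set where $|\nabla\Pi|\ge c\Pi/h$ has volume at most $Ch\gamma^{2\kappa}$ near our fixed cube. There are therefore at most $C(\gamma^\kappa/h)^2$ selected cubes of diameter $h$.

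Sum over the $C\log(1/\gamma)$ values of $h$ and over the initial cubes. We obtain $\sum h^2\le C\gamma^{-\kappa}\log(1/\gamma)\le\gamma^{-2\kappa}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $(s,\cM,I)$ be as in Proposition \ref{prop:random}. We show that $\cM$ almost surely has no non-generic singular point. Since $s$ is uniformly distributed, this proves the theorem.

Put $\kappa=\eps_0=\kappa_0/20$. Let $\mu_0$ be given by Proposition \ref{prop:growth}(a) in dimension $m=n+1$. Let $\cK$ be the compact set of non-generic elements of $\cK(\mu_0)$ in $\RR^{n+1}$. Call an element of $\cK$ \emph{split} if it is invariant in three directions; this can happen only if $n=5$. By Proposition \ref{prop:Sg}, we may choose $\sS$ to contain the cross-sections of all split elements. Choose the constants of Section \ref{sec:charts}, and insert two more, $1/k_0\gg\eta_1\gg\eta_2\gg\delta$.

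For each outcome with a non-generic singular point, let $X$ be an earliest one. Condition \eqref{eq:standing} holds for all small $r_0$. By countable additivity, it suffices to treat the outcomes for which it holds with one fixed $r_0$. Put $r_j=\gamma^jr_0$. Call $j$ \emph{smooth} for $(\cM,X)$ if $\cM$ is $\eta_2$-close to an element of $\cK$ at $(X,r_j)$, and \emph{rough} otherwise.

\subsection{The measure of a class}
For a point $Y$ of spacetime, let $Q(Y,r)$ be a rational cylinder of comparable size that contains the parabolic ball of radius $Rr$ about $Y$ in $\RR^{n+2}\times\RR$. Define the event
\[
\mathcal A(Y,r,q)=\{I(Q(Y,r))\ge r^{n+3-q}\}.
\]
By Proposition \ref{prop:random}(c) and Markov's inequality,
\begin{equation}\label{eq:markov}
\mathbb P\big(\mathcal A(Y,r,q)\big)\le Cr^{1+q}.
\end{equation}

\begin{lemma}\label{lem:events}
For each of our outcomes, the following hold for all large $j$.
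\begin{enumerate}
\item[(a)] Either at most $2\eps_0j$ of the first $j$ indices are rough, or $\mathcal A(Y,2r_j,8)$ occurs for all $Y\in P_{r_j}(X)$.
\item[(b)] The event $\mathcal A(Y,2r_j,1+2\kappa_0)$ occurs for all $Y\in P_{r_j}(X)$. It also occurs if $Y=Y(y_*)$ is the center of a chart that fits $(\cM,X)$ and has scale $r_j$ and radius $\rho\le\gamma^{\kappa j}r_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a time $t_1$ slightly before $t_X$. All singular points at that time are generic, so they have zero measure \cite{Wh1}. Hence $W$ is bounded on the approximating flows $\cM_i(t_1)$ outside a set of arbitrarily small Gaussian measure.

Apply Proposition \ref{prop:growth} to the $\cM_i$, centered at $X$ and rescaled so that $t_1$ becomes $-1$. Then let $i\to\infty$. The rescaling costs a constant factor, which is absorbed by the smaller exponents in our statement. By (S3), the slices about $X$ lie outside $\overline\cU$. As $\delta$ is small, closeness to $\cK$ at one scale in $[r_{i+1},r_i]$ makes the index $i$ smooth. This gives (a) and the first part of (b).

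The center of a chart as in (b) tends to $X$ as $j\to\infty$. By \eqref{eq:standing} and Lemma \ref{lem:charttame}, it is $\delta_1/2$-pinched down to scale $r_j/4$, and its slice at scale $r_j$ lies outside $\overline\cU$. So Proposition \ref{prop:growth}(b) applies with this center as well.
\end{proof}

\subsection{The tree of classes}
We sort the pairs $(\cM,X)$ into nested classes at levels $j=0,1,\dots$. Each class has a radius $\rho\ge r_j$ and is of one of two kinds. In a \emph{ball class}, all the points $X$ lie in one parabolic ball of radius $\rho=r_j$. In a \emph{chart class}, one chain with last scale $r_j$ and last radius $\rho$ fits all the members.

Whenever we distinguish a member of a class, we discard the other outcomes with the same value of $s$. This happens countably often, so it removes a null set. The distinguished flow is then disjoint from all the others.

Start with finitely many ball classes at level $0$. Given a ball class at level $j$, separate the members for which $j$ is rough. Cover these by $C\gamma^{-8}$ ball classes of level $j+1$, and call this a \emph{rough step}.

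Among the remaining members distinguish one, and let $\Sigma\in\cK$ be a shrinker to which it is $\eta_2$-close. By Lemma \ref{lem:spine} and compactness, the following holds up to an error that tends to zero with $\eta_2$ and $\delta$. At scale $r_j$, all the remaining flows agree with the flow of $\Sigma$, and their points $X$ lie on its spine. There are two cases.

\emph{Case 1: $\Sigma$ is not within $\eta_1$ of a split element of $\cK$.} Then the spine has dimension at most $2$. Cover the remaining members by $C\gamma^{-2}$ ball classes of level $j+1$.

\emph{Case 2: $\Sigma$ is within $\eta_1$ of a split element.} Choose coordinates adapted to that element and start a chain at scale $r_j$. Take $\xi$ and $T$ constant, equal to the coordinates of the distinguished point. For the first $k_0$ steps keep $Y$ fixed, and at each step cover $B$ by $C\gamma^{-3\kappa}$ balls of relative radius $\gamma^\kappa$. These charts fit because $\eta_1\ll1/k_0$. Indeed, the $w_k^y$ are arbitrarily small where $\Xi$ is bounded, and \eqref{eq:trivial} applies where $\Xi$ is large.

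At step $k\ge k_0$ of a chain we proceed as follows.
\begin{itemize}
\item If $E_k\le\bar E/k^2$, apply Proposition \ref{prop:subdivide}. When $k$ is a multiple of $k_0$, first split the class according to the cross-section in Lemma \ref{lem:net}. This gives at most $|\sS'|\le\gamma^{-\kappa k_0}$ parts.
\item If $E_k>\bar E/k^2$, end the chain, and cover the class by $CE_k^{-3}$ ball classes of the same level. This multiplies the sum of the squared radii by $C/E_k\le Ck^2/\bar E\le\gamma^{-\kappa k}$.
\end{itemize}

\subsection{Conclusion}
Give a class the weight $\rho^2\gamma^{7i}$, where $i$ is the number of rough steps in its history. A step from a ball class, or one of the first $k_0$ steps of a chain, multiplies the total weight by at most $C\gamma^{-\kappa}\le\gamma^{-2\kappa}$. By Proposition \ref{prop:subdivide}, so does every later step of a chain. Changing cross-sections and ending chains each cost a factor of at most $\gamma^{-\kappa}$ per step. So the total weight at level $j$ is at most $C\gamma^{-5\kappa j}$, where from now on $C$ is any constant independent of $j$.

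Since $\rho\ge r_j$, the number of classes at level $j$ with at most $2\eps_0j$ rough steps is at most
\[
Cr_j^{-2-5\kappa-14\eps_0}\le Cr_j^{-2-\kappa_0}.
\]
Let $\mathcal A_j$ be the union of two families of events. The first consists of $\mathcal A(Y,2r_j,1+2\kappa_0)$, where $Y$ runs over the centers of these classes. The second consists of $\mathcal A(Y,2r_j,8)$, where $Y$ runs over an $r_j$-net in a fixed compact set that contains all singular points. By \eqref{eq:markov},
\[
\mathbb P(\mathcal A_j)\le Cr_j^{-2-\kappa_0}\,r_j^{2+2\kappa_0}+Cr_j^{-8}\,r_j^{9}\longrightarrow0 .
\]
By Lemma \ref{lem:events}, each outcome that we have not discarded belongs to $\mathcal A_j$ for all large $j$. These outcomes therefore form a null set. This completes the proof of Theorem \ref{thm:main}. \qed

\begin{thebibliography}{CCMS3}

\bibitem[And]{And} B. Andrews, \emph{Noncollapsing in mean-convex mean curvature flow}, Geom. Topol. 16 (2012).

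\bibitem[ALM]{ALM} B. Andrews, M. Langford, J. McCoy, \emph{Non-collapsing in fully non-linear curvature flows}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 30 (2013).

\bibitem[BK]{BK} R. Bamler, B. Kleiner, \emph{On the multiplicity one conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.

\bibitem[BL]{BL} R. Bamler, Y. Lai, \emph{Classification of ancient cylindrical mean curvature flows and the mean convex neighborhood conjecture}, arXiv:2512.24524.

\bibitem[Bre]{Bre} S. Brendle, \emph{A sharp bound for the inscribed radius under mean curvature flow}, Invent. Math. 202 (2015).

\bibitem[CCMS1]{CCMS1} O. Chodosh, K. Choi, C. Mantoulidis, F. Schulze, \emph{Mean curvature flow with generic initial data}, Invent. Math. 237 (2024).

\bibitem[CCMS2]{CCMS2} O. Chodosh, K. Choi, C. Mantoulidis, F. Schulze, \emph{Mean curvature flow with generic low-entropy initial data}, Duke Math. J. 173 (2024).

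\bibitem[CCMS3]{CCMS3} O. Chodosh, K. Choi, C. Mantoulidis, F. Schulze, \emph{Revisiting generic mean curvature flow in $\RR^3$}, arXiv:2409.01463.

\bibitem[CCS]{CCS} O. Chodosh, K. Choi, F. Schulze, \emph{Mean curvature flow with generic initial data II}, arXiv:2302.08409.

\bibitem[CMS]{CMS} O. Chodosh, C. Mantoulidis, F. Schulze, \emph{Mean curvature flow with generic low-entropy initial data II}, arXiv preprint (2023).

\bibitem[CIM]{CIM} T. Colding, T. Ilmanen, W. Minicozzi, \emph{Rigidity of generic singularities of mean curvature flow}, Publ. Math. IH\'ES 121 (2015).

\bibitem[CM1]{CM1} T. Colding, W. Minicozzi, \emph{Generic mean curvature flow I: generic singularities}, Ann. of Math. 175 (2012).

\bibitem[CM2]{CM2} T. Colding, W. Minicozzi, \emph{Smooth compactness of self-shrinkers}, Comment. Math. Helv. 87 (2012).

\bibitem[DHS]{DHS} J. Daniels-Holgate, O. Hershkovits, G. Sz\'ekelyhidi, \emph{Generic mean curvature flow has finitely many singularities}, arXiv:2610.12763.

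\bibitem[ES]{ES} L. C. Evans, J. Spruck, \emph{Motion of level sets by mean curvature I}, J. Differential Geom. 33 (1991); \emph{IV}, J. Geom. Anal. 5 (1995).

\bibitem[HK]{HK} R. Haslhofer, B. Kleiner, \emph{Mean curvature flow of mean convex hypersurfaces}, Comm. Pure Appl. Math. 70 (2017).

\bibitem[HW]{HW} O. Hershkovits, B. White, \emph{Nonfattening of mean curvature flow at singularities of mean convex type}, Comm. Pure Appl. Math. 73 (2020).

\bibitem[Ilm1]{Ilm} T. Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. 108 (1994).

\bibitem[Ilm2]{IlmP} T. Ilmanen, \emph{Problems in mean curvature flow}, notes (2003).

\bibitem[SS]{SS} R. Schoen, L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. 34 (1981).

\bibitem[SW]{SW} A. Sun, Z. Wang, \emph{Compactness of self-shrinkers in $\RR^3$ with fixed genus}, Adv. Math. 367 (2020).

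\bibitem[Wa]{Wa} L. Wang, \emph{Asymptotic structure of self-shrinkers}, arXiv:1610.04904.

\bibitem[Wh1]{Wh1} B. White, \emph{Stratification of minimal surfaces, mean curvature flows, and harmonic maps}, J. Reine Angew. Math. 488 (1997).

\bibitem[Wh2]{Wh2} B. White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. 161 (2005).

\bibitem[Wic]{Wic} N. Wickramasekera, \emph{A general regularity theory for stable codimension 1 integral varifolds}, Ann. of Math. 179 (2014).

\bibitem[Y1]{Y1} Y. Yomdin, \emph{The geometry of critical and near-critical values of differentiable mappings}, Math. Ann. 264 (1983).

\bibitem[Y2]{Y2} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987).

\end{thebibliography}

\end{document}
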